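\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Sym}{\operatorname{Sym}}
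\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Symmetric power functoriality for $\GL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a totally real or CM field. We show that every symmetric power of a cuspidal automorphic representation of $\GL_3(\A_F)$ is automorphic, provided that one of its local parameters has infinite projective image. Neither self-duality nor algebraicity is assumed. For $\GL_2$ the same holds without the proviso.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Say that a cuspidal automorphic representation of $\GL_n(\A_F)$ is \emph{of finite type} if all of its local parameters have finite image in $\PGL_n(\C)$. Our main result is as follows.

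\begin{introthm}\label{thmA}
Let $F$ be a totally real or CM field, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_F)$. Suppose either that $n=2$, or that $n=3$ and $\pi$ is not of finite type. Let $R$ be an algebraic representation of $\GL_n$, for example $\Sym^k$. Then there is an isobaric sum $R(\pi)$ of unitary cuspidal representations such that
\[ \rec_{F_v}(R(\pi)_v)\cong R\circ\rec_{F_v}(\pi_v) \]
at every finite place $v$, and also at every infinite place if $\pi_\infty$ is tempered.

Suppose moreover that $\pi$ is not of finite type, is not induced from a Hecke character, and, if $n=3$, is not essentially self-dual. Then $R(\pi)$ is cuspidal whenever $R$ is irreducible.
\end{introthm}

The representations of finite type should be the twists of those attached to Artin representations. For $n>1$, a regular algebraic representation is never of finite type, and neither is a representation with a Steinberg component. Thus the theorem applies to all cohomological cusp forms on $\GL_3$, self-dual or not, and to all Maass forms on $\GL_3$ outside this exceptional class. Serre's equidistribution criterion gives the following consequence.

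\begin{introcor}\label{corB}
Let $n=3$ and let $\pi$ be as in the second paragraph of Theorem \ref{thmA}. For every irreducible $R$ of dimension greater than $1$, the function $\prod_{v\nmid\infty}L(s,\pi_v,R)$ is entire. The Satake parameters of $\pi$ are unitary, and their images are equidistributed among the conjugacy classes of $\mathrm{PU}(3)$.
\end{introcor}

\subsection*{Earlier work}
For $n=2$, the lifts $\Sym^2$, $\Sym^3$ and $\Sym^4$ were constructed over any number field in \cite{GJ,KS,Kim}. Newton and Thorne \cite{NT}, completing the programme of Clozel and Thorne \cite{CT}, constructed all symmetric powers when $F$ is totally real and $\pi_\infty$ is essentially square-integrable. Their theorem is a special case of Theorem \ref{thmA}. They apply automorphy lifting theorems to the symmetric powers of a Galois representation, which must therefore have distinct Hodge--Tate weights. When $n=3$ this fails for all large $k$, even if $\pi$ has a Galois representation. For general $\pi$ on $\GL_3$ I know of no construction in the literature even of $\Sym^2\pi$ (cf.~\cite{Tsa}). The closest result is Gan's adjoint lifting \cite{Gan}.

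\subsection*{From tensor products to symmetric powers}
The representation ring of $\GL_3$ is generated by the standard representation, its dual and $\det^{\pm1}$. Given tensor product functoriality, $R(\pi)$ therefore exists as a \emph{difference} of isobaric representations. The problem is to show that nothing is subtracted. This is not formal: the virtual representation $\Sym^2\pi-\wedge^2\pi$ has a genuine Satake parameter at almost every place, yet it is in general not automorphic.

We solve the problem by using integrality. The Sato--Tate measure of $\pi$ on the maximal torus has, after scaling, integer Fourier coefficients. By the idempotent theorem of Helson, Rudin and Cohen, its absolutely continuous part has a Laurent polynomial as density. If this density is non-zero and $\Ad\,\pi$ is cuspidal, we count cuspidal constituents by means of the vertices of Newton polygons, much as in Weyl's proof of the character formula, and find that the density is Weyl's. If the density is zero, a few Fourier coefficients show that $\pi$ is of finite type.

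\subsection*{The construction of tensor products}
The tensor products that we need are built in two steps. The first is to construct $\Pi\boxtimes\Pi'$ for regular algebraic, conjugate self-dual $\Pi,\Pi'$ satisfying some local conditions. Following Dieulefait \cite{Die} and Arias-de-Reyna, Dieulefait and P\'erez \cite{ADP}, we join $\Pi$ to an automorphic induction by a chain of congruences. We do not exhibit the chain. We show that a Hecke algebra for a definite unitary group has connected spectrum, as Mazur did for modular curves \cite[II.10]{Maz}.

The second step is a converse theorem in which one twists only by such representations $\Pi$. As in \cite{CPS}, we show that a formal Whittaker series is automorphic. One application of this theorem gives $\Pi\boxtimes\tau$ for any cuspidal $\tau$, and a second gives $\tau\boxtimes\tau'$. We use here the base change of generic representations of unitary groups in the form given by Mok \cite{Mok}, which rests on the stabilization of the twisted trace formula.

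\subsection*{What is not proved}
One would like Theorem \ref{thmA} for all $n$, all $F$ and all $\pi$. For $n=4$, and for $\pi$ of finite type on $\GL_3$, we obtain $R(\pi)$ only as a difference of isobaric representations. This still gives the meromorphic continuation of $L(s,\pi,R)$. For $n\geq5$ we lack the exterior powers. We also do not prove that $\pi_\infty$ is always tempered.

\subsection{Organization of this paper}
In \S\ref{sec:regular} we construct tensor products in regular weight, and in \S\ref{sec:converse} we prove the converse theorem. These two sections are independent. They are combined in \S\ref{sec:tensor}. Theorem \ref{thmA} is proved in \S\ref{sec:end}, which uses the earlier sections only through Theorem \ref{thm:tensor}.

\subsection{Notation}
We regard $\rec_{F_v}(\pi_v)$ as a representation of $W_{F_v}\times\SU(2)$, or of $W_{F_v}$ if $v$ is infinite. Its irreducible summands are twists of unitary representations by characters $|\cdot|^t$ with $t$ real, and we call these $t$ the \emph{exponents} of $\pi_v$. A \emph{unitary isobaric} representation is an isobaric sum of unitary cuspidal ones. Its local components are irreducibly induced, and have exponents in $(-1/2,1/2)$. We use freely the analytic properties of Rankin--Selberg $L$-functions, strong multiplicity one \cite{JS}, and cyclic base change and induction \cite{AC}. An $L$-function is \emph{nice} if its completion is entire, bounded in vertical strips, and satisfies the expected functional equation.

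In \S\S\ref{sec:regular}--\ref{sec:converse}, $E$ is a CM field with maximal totally real subfield $F$. For each place $v$ of $F$ which splits in $E$ we fix a place $\widetilde v$ above it. RACSDC means regular algebraic, conjugate self-dual and cuspidal. Such a representation $\pi$ is tempered, and has $l$-adic Galois representations $r_\pi=r_{\pi,\iota}$ satisfying local-global compatibility at every finite place \cite{Car12,Car14}. Its parameters at infinity have the form $\bigoplus_i(z/\bar z)^{a_i}$. We call these data its \emph{weight}, and the numbers $|a_i-a_j|$, $i\neq j$, its \emph{gaps}. In rank $m$, weight $0$ means Hodge--Tate weights $0,\dots,m-1$. We write $\epsilon$ for the cyclotomic character. Adequacy is meant in the sense of \cite[Definition 2.20]{Tho17}. In dimension $n$ and characteristic $l\geq2n+2$ it follows from irreducibility \cite{Tho12}.

\section{Automorphy of a regular tensor product}\label{sec:regular}

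Fix an odd integer $m\geq3$. In this section we prove Theorem \ref{thm:regular} by moving along congruences whose characteristics we cannot control. We therefore need a space of automorphic forms in which an automorphy lifting theorem applies at \emph{every} prime. We first collect local conditions which allow this.

\subsection{Linked representations}
Let $K/\Q_q$ be finite. Let $\rho,\rho'$ be $l$-adic representations of $G_K$, de Rham if $q=l$, with pure Weil--Deligne representations. We call them \emph{linked} if, for some finite $K'/K$ and some choice of lattices, their restrictions to $G_{K'}$ have trivial reduction and lie on a common geometric irreducible component of the generic fibre of the lifting ring. When $q=l$ we mean here the semistable lifting ring of a fixed Hodge type.

By purity these are regular points \cite{All}. Two lattices in the same representation lie on a common component once $K'$ is large enough, by the proof of \cite[Lemma 1.4.1]{BLGGT}. So being linked is an equivalence relation, and can be tested with any lattices. It is preserved by duality and by tensor product with a fixed pure representation.

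We use two kinds of tame inertial type for $\Q_l$. Both are given by integers $l>\mu_1>\dots>\mu_m\geq0$ and the fundamental characters $\omega_1,\omega_m$. The \emph{split} type is $\bigoplus_i\omega_1^{\mu_i}$. The \emph{cuspidal} type is $\bigoplus_{i}\omega_m^{kl^i}$, where $k=\sum_i\mu_il^{i-1}$.

\begin{lemma}\label{lem:linked}
There is a non-zero $P_m\in\Z[X_1,\dots,X_m]$ with the following property. Call a type as above \emph{generic} if $l\nmid P_m(\mu)$. Let $\pi,\pi'$ be RACSDC of rank $m$ and weight $0$, with $\rbar_\pi\cong\rbar_{\pi'}$ in characteristic $l$. Then $r_\pi$ and $r_{\pi'}$ are linked at the finite place $w$ of $E$ in each of these cases:
\begin{enumerate}
\item $w\nmid l$, and both are potentially unramified at $w$.
\item $\pi_w$ and $\pi'_w$ are unramified twists of the Steinberg representation.
\item $w\mid l$, $l>m$, and $E_w/\Q_l$, $\pi_w$ and $\pi'_w$ are unramified.
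\item $E_w=\Q_l$, and $\pi_w,\pi'_w$ have the same generic type.
\end{enumerate}
\end{lemma}
\begin{proof}
Case (1) holds because the unramified lifting ring is formally smooth. Unramified twists of one representation are linked, which gives (2) when $w\nmid l$.

Consider (2) with $w\mid l$. After unramified twists, both representations are upper triangular with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-m}$. They are the fibres at $t=0,1$ of a representation of the same shape over $L[t]$, with $L/\Q_l$ finite. Indeed, one can interpolate one superdiagonal at a time, because $H^2(E_w,\Q_l(j))=0$ for $j\geq2$. All fibres are ordinary, hence semistable. After conjugating by a diagonal matrix and restricting to an open subgroup, the family is defined over the domain $\cO_L\langle t\rangle$ and has trivial reduction. So it lies in one component.

In cases (3) and (4) choose lattices with semisimple reduction. We get two points of one potentially crystalline lifting ring $R$, and it suffices to show that $R[1/l]$ is geometrically irreducible. In case (3), $R$ is formally smooth \cite[Lemma 2.4.1]{CHT}.

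In case (4) we use \cite[Theorem 7.3.2]{LLHLM}. It says that $R$ is a domain, and is up to formal variables a completed local ring of a flat projective local model, provided that $\mu$ avoids modulo $l$ a polynomial depending only on $m$ and the ramification index of the coefficient ring. The number of geometric components of $R[1/l]$ is at most the multiplicity of the special fibre of $R$. It is therefore at most the degree of the local model, which is bounded by some $C=C(m)$. If $l>C$, all the components are then defined over a tamely ramified coefficient ring of index $C!$. We take for $P_m$ the product of $C!$ and the polynomials for the indices $1$ and $C!$.
\end{proof}

\begin{theorem}[Thorne]\label{thm:ALT}
Let $n\geq3$ be odd and let $l$ be any prime. Let $\rho:G_E\to\GL_n(\overline\Q_l)$ be almost everywhere unramified, with $\rho^c\cong\rho^\vee\epsilon^{1-n}$ and $\rhobar(G_{E(\zeta_l)})$ adequate. Suppose that $\rhobar\cong\rbar_\Pi$ for a RACSDC representation $\Pi$, and that $\rho$ and $r_\Pi$ are linked at every finite place. Then $\rho$ is automorphic.
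\end{theorem}
\begin{proof}
Make a soluble base change, preserving the image of $G_{E(\zeta_l)}$, after which $\rho$ and $r_\Pi$ lie on a common component at every place. If they are crystalline above $l$, the result is \cite[Theorem 5.1]{Tho17}, whose extra hypothesis for $l=2$ concerns only even $n$.

In general one runs the same proof with Iwahori level and the semistable lifting ring at each $w\mid l$. For odd $l$ this is written out in \cite[\S3]{ADP}. For any $l$, the patching argument uses three facts about the ring at $w$. The forms being patched define points of it \cite{Car14}. It is flat and equidimensional of dimension $1+n^2+[E_w:\Q_l]n(n-1)/2$ \cite{Kis}. The point $r_\Pi$ lies on only one component \cite{All}. These references cover the semistable case. So the support of the patched module is a union of components, and it contains the one through $r_\Pi$ and $\rho$.
\end{proof}

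\subsection{The statement}\label{subsec:statement}
Choose primes $l_1\neq l_2$ which split completely in $E$, and generic cuspidal types $\tau_i$ of dimension $m$ for $\Q_{l_i}$, with the following property: for every prime $l$ there is an $i$ such that $l\neq l_i$ and $\tau_i$ is multiplicity free modulo $l$.

Such choices exist with $l_1,l_2$ arbitrarily large. Given a large $l_1$, Zsigmondy's theorem gives a prime $t_1$ modulo which $l_1$ has order $m$. Most $\mu$ are generic, so two consecutive values of $k$ occur, and we take one prime to $t_1$. Then $\tau_1$ is multiplicity free modulo every $l\neq t_1$. Repeat with $l_2\equiv1\bmod l_1t_1$. The sets $\{l_1,t_1\}$ and $\{l_2,t_2\}$ are disjoint.

A RACSDC representation $\Pi$ of rank $m$ is \emph{of the first kind} if it has inertial type $\tau_i$ at $\widetilde v$ for all $v\mid l_i$, $i=1,2$.

Given such a $\Pi$ and an odd $m'>m$, choose primes $l_3\neq l_4$, congruent to $1$ modulo $m'$ and split completely in $E$, above which $\Pi$ is unramified. For $j=3,4$ let $\tau_j$ be the inertial type of the induction of a character of conductor $2$ from a totally ramified cyclic extension of $\Q_{l_j}$ of degree $m'$. Wild inertia acts by $m'$ distinct characters, permuted transitively by inertia. So $\tau_j$ is irreducible modulo every $l\neq l_j$. A RACSDC representation $\Pi'$ of rank $m'$ is \emph{of the second kind} if it has type $\tau_j$ at $\widetilde v$ for all $v\mid l_j$, $j=3,4$, and all its gaps exceed all the gaps of $\Pi$.

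\begin{theorem}\label{thm:regular}
If $\Pi$ is of the first kind and $\Pi'$ is of the second kind, then $\Pi\boxtimes\Pi'$ exists as a RACSDC representation, with the expected parameter at every place.
\end{theorem}

Put $n=mm'$. We will consider pairs $(\pi,\pi')$ over soluble CM extensions of $E$ in which $l_1,\dots,l_4$ split completely. We always assume that $\pi$ has types $\tau_1,\tau_2$, is unramified above $l_3l_4$, and has weight $0$ or the weight of $\Pi$, and that $\pi'$ has types $\tau_3,\tau_4$ and the weight of $\Pi'$. Then
\[ \rho=r_\pi\otimes r_{\pi'}\otimes\epsilon^{-(m-1)(m'-1)/2} \]
is Hodge--Tate regular. Call the pair \emph{good} if $\rho$ is automorphic. This does not depend on $l$ or $\iota$. By the next lemma and \cite[Lemma 2.2.2]{BLGGT}, it is unaffected by the base changes that we allow. We must show that $(\Pi,\Pi')$ is good.

\begin{lemma}\label{lem:irred}
For every $l$, $\rhobar$ is irreducible. There is a $B\geq2n+2$, depending only on $n$ and the weights, such that $\rhobar|_{G_{E(\zeta_l)}}$ is irreducible if $l>B$ and $E,\pi,\pi'$ are all unramified at some place above $l$.
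\end{lemma}
\begin{proof}
The representation $\rbar_\pi$ is irreducible on a decomposition group above $l_1$ or $l_2$. An inertia group above $l_3$ or $l_4$ acts trivially on $\rbar_\pi$ and irreducibly on $\rbar_{\pi'}$. So $\rhobar$ is irreducible.

If it becomes reducible over $E(\zeta_l)$, then $\rhobar\cong\rhobar\otimes\eta$ for a non-trivial power $\eta$ of $\overline\epsilon$ with $\eta^n=1$. At the given place, $\eta$ is a ratio of two inertial characters of $\rhobar$. By Fontaine--Laffaille theory it is a product of fundamental characters with bounded exponents. For large $l$, the relation $\eta^n=1$ forces these exponents to vanish. But $\eta$ is ramified there.
\end{proof}

\subsection{Changing the weight and level}
We use two theorems of \cite{BLGGT} at primes $p>2n+2$ such that $\zeta_p\notin E$ and $\rhobar|_{G_{E(\zeta_p)}}$ is irreducible. Suppose that the representations concerned are potentially diagonalizable above $p$. Theorem 4.4.1 there gives a congruent RACSDC representation lying on the components of prescribed local lifts at a finite set of split places, and unramified elsewhere. Theorem 4.2.1 there shows that of two congruent pairs, one is good if and only if the other is.

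\smallskip\noindent\emph{Passing to weight $0$.}
Take $p_0>B$ above which $E,\Pi,\Pi'$ are unramified. Make a soluble base change, disjoint from the field cut out by $\rhobar$ and $\zeta_{p_0}$, after which the places above $p_0$ are split over $F$, $\rbar_\Pi$ and $\overline\epsilon$ are trivial at these places, and $\rbar_\Pi$ is unramified outside $l_1l_2$. Prescribing the lift $\bigoplus_i\epsilon^{-i}$ above $p_0$, we get $\pi_1$ of weight $0$, unramified outside $l_1l_2$. It suffices to show that $(\pi_1,\Pi')$ is good.

Let $L/E$ be a cyclic CM extension of degree $m$, coming from $F$, which is inert above $l_1l_2$ and split above $l_3l_4$. A conjugate self-dual algebraic Hecke character $\chi$ of $L$ can be prescribed at infinity and on the units at finitely many split places \cite[Lemma 4.1.6]{CHT}. So we can arrange that its automorphic induction $\pi_2$ has weight $0$ and types $\tau_1,\tau_2$, and is unramified above $l_3l_4$. The pair $(\pi_2,\Pi')$ is good, its product being induced from $\Pi'_L\otimes\chi$. (The same construction shows that representations of the second kind exist.) After another base change, $\pi_2$ is unramified outside $l_1l_2$, $E/F$ is unramified at all finite places, and $F\neq\Q$.

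\smallskip\noindent\emph{The Steinberg places.}
Let $\cL_0$ be the set of primes, other than $l_1,\dots,l_4$, which are at most $m$ or above which $E$ or $\Pi'$ is ramified. Fix a large prime $p$ split completely in $E$. Let $M$ be the normal closure of the extension of $E$ cut out by $\rbar_{\pi_1}$, $\rbar_{\pi_2}$ and $\overline\epsilon$ modulo $p$, and put $k=[M:\Q]$.

There are a prime $l_0$ split in $M$ and a real cyclic field $C$ of conductor $l_0$, in which $l_1,\dots,l_4$ split and each prime of $\cL_0$ has residue degree divisible by $k$. To see this, adjoin to $M(\zeta_{2k^j})$ the $k^j$-th roots of all these primes. The Galois group has bounded index in the corresponding power of $\Z/k^j$ as $j\to\infty$. Choose $l_0$ whose Frobenius has coordinate $0$ at each $l_i$ and a coordinate of order divisible by $k$ at each prime of $\cL_0$, and take $C\subset\Q(\zeta_{l_0})$ of degree $k^j$. Replace $E$ by $EC$. Now every place above $\cL_0\cup\{l_0\}$ is split over $F$, and $\rbar_{\pi_1},\rbar_{\pi_2},\overline\epsilon$ are trivial there.

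Choose a finite non-empty set $\mathcal W$ of split places of $F$, away from all the primes named so far, which generates the class group of the torus $U_1=\ker(\mathbf N_{E/F})$. Only finitely many monic polynomials of degree $m$ over $E$ have all their complex roots on the unit circle, coefficients integral away from $\mathcal W$, and coefficients of valuation at least $-m$ above $\mathcal W$. Choose a new prime $q$ which splits completely in $M$, in $E$ and in all their splitting fields. Put
\[ \cL_{\mathrm{St}}=\cL_0\cup\{l_0,q\},\qquad\cL=\cL_{\mathrm{St}}\cup\{l_1,\dots,l_4\}\cup\{l\leq B\}. \]

\smallskip\noindent\emph{Places which enlarge the image.}
As $p$ is large, we can choose integers $p^2>a_1>\dots>a_m\geq0$ and $a'_1,\dots,a'_{m'}$ with these properties: $a_1\equiv a'_1\equiv1\bmod p$; the others are divisible by $p$; the sums $a_i+a'_j$ are distinct modulo $p^2$; and $P_m(-a/p^2)\neq0$. Suppose that $E_u=\Q_l$ with $l\equiv1\bmod p^2$, and put $\chi_u=\omega_1^{(l-1)/p^2}$. Then the type $\tau_u=\bigoplus\chi_u^{a_i}$ is generic if $l$ is large. Put $\tau'_u=\bigoplus\chi_u^{a'_j}$.

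There are finitely many non-trivial extensions $K/E$ of degree at most $n$ unramified outside $\cL$. For each, choose such a place $u$ which does not split completely in $K$, and at which $\rbar_{\pi_1},\rbar_{\pi_2},\rbar_{\Pi'}$ modulo $p$ have semisimple Frobenius. This is possible by Chebotarev's theorem: take a high $p$-power of an element of $G_{E(\zeta_{p^2})}$ acting non-trivially on the normal closure of $K$. We take the places $u$ to have distinct, new residue characteristics.

Let $\cS$ be the set of RACSDC representations of the first kind and of weight $0$ which are unramified twists of Steinberg above $\cL_{\mathrm{St}}$, have type $\tau_u$ at each $u$, and are unramified away from $\cL_{\mathrm{St}}$, $l_1l_2$ and the places $u,u^c$. The necessary local lifts of $\rbar_{\pi_1},\rbar_{\pi_2}$ exist by construction. So, by congruences modulo $p$, we may suppose that $\pi_1,\pi_2\in\cS$, and that $\Pi'$ has type $\tau'_u$ at each $u$ and its original types elsewhere.

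\begin{lemma}\label{lem:adequate}
For every $\pi\in\cS$ and every $l$, the pair $(\pi,\Pi')$ has $\rhobar(G_{E(\zeta_l)})$ adequate.
\end{lemma}
\begin{proof}
If $l\notin\cL$, Lemma \ref{lem:irred} applies, since some place above $l$ is different from all the $u,u^c$.

Let $l\in\cL$. Suppose that $\rhobar$ is induced from $K\neq E$. Inertia at $u$ and $u^c$ acts through a $p$-group and $p>n$, so $K$ is unramified outside $\cL$. Inertia at $u$ acts by distinct characters, whose eigenlines are stable under Frobenius. Each block of the induced representation is a sum of such lines, so every $u$ splits completely in $K$. This is a contradiction. Thus $\rhobar$ is primitive, and so are its two tensor factors. Its restriction to $G_{E(\zeta_l)}$ is isotypic and multiplicity free, hence irreducible. This suffices if $l\geq2n+2$.

Now let $l<2n+2$. The group $\rbar_\pi(G_E)$ contains an element conjugate to $\diag(\zeta_p,1,\dots,1)$. The normal subgroup generated by such elements is isotypic, hence irreducible. It is primitive, since its generators have order $p>m$ and so would fix every block. By Wagner's classification of such groups \cite{Wag}, its derived group is $\SL_m(k)$ or $\SU_m(k)$ for a finite field $k$, and $k$ is large because $p$ is. This derived group is normal in $\rbar_\pi(G_E)$, so has index prime to $l$. The same holds for $\Pi'$. As $m\neq m'$, Goursat's lemma shows that $\rhobar(G_{E(\zeta_l)})$ contains the central product of the two derived groups as a normal subgroup of index prime to $l$.

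Each factor is adequate in its natural representation \cite[Theorem 11.5]{GHT}, and has $H^1=H^2=0$ with coefficients in $\mathbf F_l$. By the K\"unneth formula the product is adequate, and adequacy passes to an overgroup of index prime to $l$. This last argument is due to Guralnick \cite[\S2.2]{ADP}.
\end{proof}

\subsection{Connectedness}
Join two members of $\cS$ if their Hecke eigenvalues are congruent modulo some prime of $\overline\Q$. At every finite place, or at its conjugate, one of the cases of Lemma \ref{lem:linked} applies to them. By Lemma \ref{lem:adequate} and Theorem \ref{thm:ALT}, the goodness of $(\pi,\Pi')$ therefore depends only on the connected component of $\pi$. Since $(\pi_2,\Pi')$ is good, the next proposition completes the proof of Theorem \ref{thm:regular}.

\begin{proposition}
The graph $\cS$ is connected.
\end{proposition}
\begin{proof}
Let $G/F$ be the definite unitary group of a central simple $E$-algebra of degree $m$ which is a division algebra at the places above $\cL_{\mathrm{St}}\cup\{l_1,l_2\}$, with $G$ quasi-split at the other finite places. It exists because $m$ is odd \cite[\S3.3]{CHT}. Let $K=\prod K_v$ be the maximal compact subgroup at the division algebra places, an Iwahori subgroup below each $u$, and hyperspecial elsewhere.

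The types $\tau_1,\tau_2$ and $\tau_u$ are cut out by \emph{characters} of the groups $K_v$ \cite{BH,Roc}. Let $\theta$ be their product, and let $\mathcal A$ be the space of functions on $G(F)\backslash G(\A_F^\infty)$ which transform under $K$ by $\theta$. By base change and descent \cite[Propositions 3.3.1, 3.3.2]{CHT}, the Hecke eigensystems in $\mathcal A$ correspond to the members of $\cS$.

For $w\in\mathcal W$ put $\alpha_w=\diag(\varpi_w,1,\dots,1)$. Suppose that $\gamma\in G(F)$ is conjugate to an element of $K\alpha_wK\alpha_w^{-1}K$. Its characteristic polynomial splits above $q$, where the algebra is a division algebra. So $\gamma$ is central, and is a root of unity lying in $K$. Since $\mathcal A\neq0$, $\theta$ is trivial on these roots of unity. It follows that $\mathcal A$ has an orthonormal basis indexed by $X=G(F)\backslash G(\A_F^\infty)/K$, in which the Hecke operators have algebraic integer entries. It also follows that the Hecke graph of $\alpha_w$ on $X$ has no multiple edges, so that $[K\alpha_wK]$ has a non-zero entry at each edge. By strong approximation and the choice of $\mathcal W$, the union of these graphs is connected.

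Suppose that $\cS=\cS_1\sqcup\cS_2$ with no congruences between the two parts. Then the projector $e$ onto the $\cS_1$-part of $\mathcal A$ lies in the Hecke algebra over the integers of a number field. Each Galois conjugate of its matrix is a projector of the same sort for a conjugate of $\theta$, and so is an orthogonal projector. The diagonal entries of $e$ are therefore algebraic integers with all conjugates in $[0,1]$, and so they equal $0$ or $1$. Hence $e$ is diagonal. It commutes with each $[K\alpha_wK]$, so it is $0$ or $1$.
\end{proof}

\section{A converse theorem with cohomological twists}\label{sec:converse}

Let $N\geq2$ and $m=2N-1$. Let $\sigma$ be an irreducible admissible representation of $\GL_N(\A_E)$, with bounded exponents, whose central character $\omega_\sigma$ is trivial on $E^\times$. Let $S_0$ be the set of places of $F$ above a finite non-empty set of primes which split completely in $E$ and above which $\sigma$ is unramified. For $v\in S_0$ fix a unitary supercuspidal representation $\rho_v$ of $\GL_m(E_{\widetilde v})$.

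\begin{theorem}\label{thm:converse}
Fix a weight in rank $m$ whose gaps are sufficiently large in terms of these data. Suppose that $L(s,\Pi\times\sigma)$ is nice for every RACSDC representation $\Pi$ of this weight such that $\Pi_{\widetilde v}$ is an unramified twist of $\rho_v$ for all $v\in S_0$. Then there are cuspidal representations $\Sigma_1,\dots,\Sigma_r$ such that $\sigma_w$ is a subquotient of $\Sigma_{1,w}\times\dots\times\Sigma_{r,w}$ for every finite $w$ not above $S_0$.
\end{theorem}

Here is the idea. Take a split Hermitian space of dimension $2N$. The stabilizer of an anisotropic linear form $e$ is a unitary group in $m$ variables. For each rational $e$, the hypothesis gives an identity between two sums over Lagrangian subspaces $Y$. The term at $Y$ is a formal Whittaker series for $\sigma$ or its conjugate dual, formed with the mirabolic subgroup fixing $e|_Y$. We arrange that one side reduces to a single Lagrangian $Y_0$, while the other involves only Lagrangians transverse to $Y_0$. We then average over $e$ with $e|_{Y_0}$ fixed. The other restrictions $e|_Y$ become equidistributed, and we find that the series at $Y_0$ depends continuously on the rational vector $e|_{Y_0}$. This continuity amounts to automorphy.

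\subsection{Frames and local integrals}
Write $\A=\A_F$ and $S=S_0\cup\{v\mid\infty\}$, and let $|\cdot|$ be the norm of $\A_E^\times$. Let $M=\operatorname{Res}_{E/F}\GL_N$. Let $P\subset M$ be the subgroup with last row $\eps=(0,\dots,0,1)$, let $Z$ be the upper unipotent subgroup, and let $\psi$ be a standard generic character of $Z(F)\backslash Z(\A)$.

Let $G\subset\widetilde G$ be the isometry and similitude groups of the Hermitian matrix $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ of size $2N$, and let $\nu$ be the similitude character. For $a\in M$ put $\mathbf m(a)=\diag(a,a^{*-1})$. Let $X$ be the variety of \emph{frames}, that is, $2N\times N$ matrices $x$ of rank $N$ with $x^*Jx=0$. The group $\widetilde G$ acts on the left and $M$ on the right, and $X/M$ is the variety of Lagrangians. The frame $x_0=\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right)$ spans a Lagrangian $Y_0$.

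For a row vector $e$ of length $2N$, put $X_e=\{x\in X: ex=\eps\}$. Let $e_0=(\eps,\eps)$, and let $H\subset G$ be its stabilizer, a quasi-split unitary group in $m$ variables. By Witt's theorem, $H$ acts transitively on $X_{e_0}$ over $F$ and over each $F_v$. The stabilizer of $x_0Z$ is a maximal unipotent subgroup $N_H$, on which $\psi$ gives a generic character. For $v\mid\infty$, the quotient $X_{e_0}(F_v)/P(F_v)$ is the compact space of all Lagrangians.

Let $v\notin S$. The standard module with quotient $\sigma_v$ embeds in the space of $\psi$-Whittaker functions \cite{JS83}. Call the image $\mathcal W(\sigma_v)$. Put $s'=s+(N-1)/2$. Let $I_v(s,\sigma)$ be the space of smooth functions $f$ on $X(F_v)$ such that $a\mapsto|\det a|^{-s'}f(xa^{-1})$ lies in $\mathcal W(\sigma_v)$ for each $x$. It is a model of the representation of $G(F_v)$ induced from the standard module twisted by $|\det|^{s-1/2}$, and $\widetilde G(F_v)$ acts on it. If $W$ is a $\psi^{-1}$-Whittaker function of a generic representation $\pi_v$ of $H(F_v)$, with base change $\Pi_v$, put
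\[ \cZ(W,f)=\int_{N_H(F_v)\backslash H(F_v)}W(h)f(h^{-1}x_0)\,dh . \]

We need two facts about these Rankin--Selberg integrals; see \cite{MS} and \cite[Theorems 1.1, 1.2]{CW}. Write $\sigma^*=\sigma^{c,\vee}$.
\begin{itemize}
\item There is a rational multiple $\cM_v:I_v(s,\sigma)\to I_v(1-s,\sigma^*)$ of the standard intertwining operator, independent of $\pi_v$, such that
\begin{equation}\label{eq:localFE}
\cZ(W,\cM_vf)=\omega_{\pi_v}(-1)^N\gamma(s,\Pi_v\times\sigma_v)\,\cZ(W,f).
\end{equation}
\item For almost all $v$, let $f^0_s$ be the spherical section whose value at $x_0$ is the Asai factor $L(2s,\sigma_v,\mathrm{As})$. Then $\cM_vf_s^0$ is the corresponding section for $(1-s,\sigma^*)$, and $\cZ(W,f^0_s)=L(s,\Pi_v\times\sigma_v)$ for the normalized spherical $W$.
\end{itemize}
The intertwining operator is an integral over the frames dual to a given frame. A change of variables gives $\cM_v(gf)=\eta_{s,v}(\nu(g))\,g\cM_vf$ for $g\in\widetilde G(F_v)$. Here $\eta_s$ is an idele class character of $F$, the product of a power of $\omega_\sigma$ and a power of the norm whose exponent is affine in $s$.

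Call a section $f_s$ \emph{good} if $\cZ(W,gf_s)/L(s,\Pi_v\times\sigma_v)$ is a polynomial in $q_v^{\pm s}$ for all $g\in\widetilde G(F_v)$, all tempered generic $\pi_v$ and all $W$.

\begin{lemma}\label{lem:sections}
The sections $f_s^0$ are good. For any $v\notin S$ and $W_v\in\mathcal W(\sigma_v)$, there is a good section $f_s$ with the following properties. Both $f_s$ and $\cM_vf_s$ are polynomial in $q_v^{\pm s}$. The section $\cM_vf_s$ is supported on frames with invertible lower block. For some non-zero polynomial $p_v$ in $q_v^{\pm s}$, we have $f_s(x_0a^{-1})=p_v(s)|\det a|^{s'}W_v(a)$.
\end{lemma}
\begin{proof}
Write the standard module, twisted by $|\det|^s$, as $\times_i\,\delta_i|\det|^{z_i}$ with $\delta_i$ square-integrable, and let the $z_i$ vary independently.

Take a section $f'$ for $(1-s,\sigma^*)$ which is constant on the frames $\left(\begin{smallmatrix}b\\1\end{smallmatrix}\right)$ with $b$ in a compact open set, and vanishes off their $M(F_v)$-orbits. The operator $\cM_v^{-1}$ is a rational multiple of an intertwining integral, and at $x_0$ this is the integral over $b$. So we can choose the constant so that $\cM_v^{-1}f'$ restricts on $x_0M(F_v)$ to a non-zero rational multiple of $|\det|^{s'}W_v$. The poles of $\cM_v^{-1}$ lie on hyperplanes $z_i+z_j=\text{const}$, none of which contains the line along which $s$ varies. Clear the denominators to obtain $f_s$.

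For either kind of section, the usual bounds for Whittaker functions show that $\cZ/L$ is holomorphic when all $\Re z_i>0$. By \eqref{eq:localFE}, it is also holomorphic when all $\Re z_i<1$. These two tubes overlap, and their convex hull is the whole space. By Bochner's tube theorem, $\cZ/L$ is entire. As it is rational in $q_v^{-s}$, it is a polynomial in $q_v^{\pm s}$.
\end{proof}

Fix a finite non-empty set $S_1$, disjoint from $S$, outside which $f^0_s$ is defined. For $v\in S_1$ apply the lemma to a generator $W_v$ of $\mathcal W(\sigma_v)$ with $W_v(1)\neq0$. We get a function $f_s$ on $X(\A^S)$, and its transform $\cM f_s$, with
\[ f_s(x_0a^{-1})=p(s)|\det a|^{s'}W_\sigma(a),\qquad p(s)=L^{S\cup S_1}(2s,\sigma,\mathrm{As})\prod_{v\in S_1}p_v(s), \]
where $W_\sigma$ is a generator of $\bigotimes_{v\notin S}\mathcal W(\sigma_v)$.

\subsection{A summation formula}
Let $A$ be a large number, to be fixed in \S\ref{subsec:continuity}. The letters $c,c_1,c_2,\dots$ denote positive constants which do \emph{not} depend on $A$, on the weight, or on the order of any derivative. The value of $c$ may change from line to line. Implied constants may depend on all of these. We write $\|\cdot\|\geq1$ for the usual adelic or $S$-adic norms, and for the height of a rational point. On $X$ the norm bounds the entries and the reciprocal of the largest $N\times N$ minor, and on $Z\backslash M$ it is the infimum over the coset. We write $|x|$ for the adelic height of the vector of $N\times N$ minors of $x\in X(\A)$, normalized so that $|xa|=|x||\det a|$.

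Let $\pi_\infty$ be the generic discrete series representation of $H(F_\infty)$ whose base change has the given weight. Define $\Omega$ on $X_{e_0}(F_S)$ by $\Omega(h^{-1}x_0)=\prod_{v\in S}\overline{W_v(h_v)}$. For $v\mid\infty$, $W_v$ is a $K$-finite Whittaker function of $\pi_v$. For $v\in S_0$, it is a Whittaker function of $\rho_v$ restricted to the elements of unit determinant, and so has compact support modulo $N_H(F_v)$. We arrange that $\Omega(x_0)\neq0$.

The function $\Omega$ is supported on $\mathcal Cx_0P(F_S)$ for a compact $\mathcal C\subset H(F_S)$. Given $B$, if the gaps are large enough then $\Omega$ and all its derivatives under $H(F_\infty)$ satisfy
\begin{equation}\label{eq:decay}
\Omega(kx_0p^{-1})\ll\|p\|^{-B}\qquad(k\in\mathcal C,\ p\in Z\backslash P(F_S)).
\end{equation}
Indeed, the $K$-finite matrix coefficients of $\pi_\infty$ then decay like a large power of the norm \cite{Mil}, and $W_\infty$ is the integral of one of them against the generic character of $N_H(F_\infty)$ \cite[Theorem 7.2.1]{BP}. We take $B$ large in terms of $A$. This is the only condition on the weight.

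For $x\in X(\A)$ such that $z=e_0x_S$ lies in $E^N$, put
\[ \theta(x,f_s)=\sum_{\delta\in Z(F)\backslash M(F),\ \eps\delta=z}\Omega(x_S\delta^{-1})\,f_s(x^S\delta^{-1}). \]
This is invariant under the right action of $M(F)$ on $x$.

\begin{lemma}\label{lem:bound}
For $\Re s=A$ we have $\theta(x,f_s)\ll|x|^{-\Re s'}(\|x\|\|z\|)^c$, with absolute convergence. The same holds with $\Omega$ replaced by a derivative, and with $(\sigma,f_s)$ replaced by $(\sigma^*,\cM f_{1-s})$.
\end{lemma}
\begin{proof}
If some term is non-zero, then $x=kx_0b^{-1}$ with $k$ in a fixed compact subset of $H(F_S)\times G(\A^S)$. Here $|\det b|\asymp|x|^{-1}$. After multiplying $x$ by a rational matrix of norm $\ll\|z\|^c$, we may suppose that $z=\eps$. Then $b_S\in P(F_S)$, $\|b\|$ is bounded by a power of the original $\|x\|\|z\|$, and $\delta$ runs over $Z(F)\backslash P(F)$. By the product formula and \eqref{eq:decay}, the term at $\delta$ is
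\[ \ll|x|^{-\Re s'}\,|\det\delta b_S|^{-\Re s'}\|\delta b_S\|^{-B}\,|W'(\delta b^S)|, \]
with $W'$ in a fixed finite set of Whittaker functions of $\sigma$.

Now $W'(\delta b^S)\ll\|\delta b^S\|^c$. It vanishes unless the diagonal part $t$ of $\delta b^S$ in the Iwasawa decomposition satisfies $|t_i/t_{i+1}|_w\leq C_w$ for all $w$, where $C_w=1$ for almost all $w$. Since $\delta$ has last row $\eps$, the entry $t_N$ depends only on $b$. So this condition bounds, outside $S$, the minors formed from the last $j$ rows of $\delta$, for every $j$. These minors determine $Z(F)\delta$, and we get $\|\delta\|\ll(\|b\|\|\delta b_S\|)^c$. Since $\sum_\delta\|\delta\|^{-c}$ converges for large $c$, the lemma follows when $B$ is large in terms of $A$.
\end{proof}

Let $g\in\widetilde G(F_S)\times G(\A^S)$ be such that $e=e_0g_S^{-1}$ lies in $E^{2N}$. For each rational Lagrangian $Y$ choose a rational frame $x_Y$ with $\|x_Y\|\ll|x_Y|^c$, and put
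\[ \Theta(g,f_s)=\sum_Y\theta(g^{-1}x_Y,f_s)=\sum_{x\in X_e(F)/Z(F)}\Omega(g_S^{-1}x)\,f_s((g^S)^{-1}x). \]
For $\Pi$ as in the theorem, put
\[ \gamma_S(s)=\prod_{v\in S}\omega_{\pi_v}(-1)^N\gamma(s,\Pi_v\times\sigma_v), \]
where $\pi_v=\Pi_{\widetilde v}$ for $v\in S_0$. This does not depend on the unramified twists at $S_0$. Indeed, the factors at the two places above $v\in S_0$ are epsilon factors of equal conductor, and they are twisted in opposite directions.

\begin{proposition}\label{prop:summation}
Let $\kappa(s)=Ce^{s^2}r^s$ with $C\in\C$ and $r>0$. Then
\[ \int_{\Re s=A}\kappa(s)\Theta(g,f_s)\,ds=\int_{\Re s=1-A}\kappa(s)\gamma_S(s)\eta_s(\nu(g_S))\Theta(g,\cM f_s)\,ds. \]
\end{proposition}
\begin{proof}
Choose $\gamma\in\widetilde G(F)$ with $e\gamma=e_0$. Then $\gamma^{-1}g_S\in H(F_S)$, and $\Theta(g,f_s)$ is the value at this element of the Poincar\'e series $h\mapsto\Theta(h,f^1_s)$ on $H(F)\backslash H(\A)$, where $f^1_s=\gamma^{-1}g^Sf_s$. Since $\eta_s$ is trivial on $F^\times$, we have $\cM f^1_s=\eta_s(\nu(g_S))\gamma^{-1}g^S\cM f_s$.

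By Lemma \ref{lem:bound}, the Poincar\'e series of $f^1_s$ and of $\cM f^1_s$ have moderate growth on their respective lines. They have a fixed level and archimedean type, and they are cuspidal because $S_0\neq\emptyset$. So they lie in a fixed finite-dimensional space of cusp forms. It suffices to prove the identity after integration against a factorizable vector $\varphi$ in a cuspidal representation $\pi$ of $H(\A)$, with the given $\pi_\infty$ and with $\pi_v$ an unramified twist of $\rho_v$ for $v\in S_0$.

Both sides unfold, and both vanish unless $\varphi$ has a non-zero Whittaker function $W$. In that case they involve the same integral at $S$, multiplied by $\prod_{v\notin S}\cZ(W_v,f^1_s)$ and by $\prod_{v\notin S}\cZ(W_v,\cM f^1_s)$ respectively. By \cite[Theorems 2.5.1, 2.5.2]{Mok}, $\pi$ has a base change $\Pi$ which is compatible with local base change at every place. It is cuspidal, because $S_0\neq\emptyset$, and so it is one of the representations in the theorem. It is tempered, so every $\pi_v$ is tempered.

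By Lemma \ref{lem:sections}, the first product is $L^S(s,\Pi\times\sigma)$ times a Dirichlet polynomial. It is thus entire, of at most exponential growth in vertical strips. By \eqref{eq:localFE} and the global functional equation, it equals $\gamma_S(s)$ times the second product. Now move the contour.
\end{proof}

\subsection{Continuity of the Whittaker series}\label{subsec:continuity}
For $p\in P(F_S)$ put
\[ \xi(p)=\Omega(x_0p^{-1})\int_{\Re s=A}\kappa_0(s)p(s)|\det p|^{-s'}ds, \]
where $\kappa_0(s)=e^{s^2}r_0^s$ and $r_0$ is chosen so that $\xi(1)\neq0$. Let $\mathcal D\subset M(\A)$ be the dense set of those $a$ for which $v(a)=\eps a_S^{-1}$ lies in $E^N$. It is stable under $M(F)$ on the left and under $M(\A^S)$ on the right. On it we define the left $M(F)$-invariant function
\[ \phi(a)=\sum_{\delta\in Z(F)\backslash M(F),\ \eps\delta=v(a)}\xi(\delta a_S)W_\sigma(\delta a^S). \]

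\begin{proposition}\label{prop:continuous}
If $A$ is large enough, $\phi$ extends to a continuous function of moderate growth on $M(\A)$.
\end{proposition}
\begin{proof}
Let $T$ be large and $\|a\|\leq T$. We construct a continuous function $\phi_T$ which approximates $\phi$ when $v(a)$ has small denominator.

\smallskip\noindent\emph{Step 1: isolating $Y_0$.}
The stabilizer of $x_0$ in $\widetilde G$ consists of the matrices $\left(\begin{smallmatrix}1&b\\0&\lambda\end{smallmatrix}\right)$ with $b^*=-b$ and $\lambda\in\mathbf G_m$. Such a matrix sends $e_0$ to $(\eps,\eps b+\lambda\eps)$, and the linear map $(b,\lambda)\mapsto\eps b+\lambda\eps$ is surjective. So for $y\in E_S^N$ near $\eps$ there is an analytic family $n(y)\in\widetilde G(F_S)$ fixing $x_0$, with $e_0n(y)^{-1}=(\eps,y)$.

Let $t\in\A^{S,\times}$ be a power of a fixed uniformizer with $|t|\asymp T^{c_1}$. Put
\[ g=g(a,y)=\mathbf m(ta)n(y),\qquad\kappa(s)=\kappa_0(s)\omega_\sigma(t)^{-1}|\det ta|^{-s'}. \]
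Then $e=e_0g_S^{-1}=(v(a),ya_S^*)$. Suppose that $e$ is rational, and apply Proposition \ref{prop:summation}. The term at $Y_0$ on the left is exactly $\phi(a)$.

Put $h(Y)=|\det ta||g^{-1}x_Y|$. A minor of $x_Y$ using $j$ rows of the lower block is multiplied by $t^{2j-N}$ under $\mathbf m(t)^{-1}$. If $Y\neq Y_0$, some minor with $j\geq1$ is non-zero, so $h(Y)\gg T^{-c}|t|^2$. We choose $c_1$ so that this gives $h(Y)\gg T$. We also have $h(Y)\gg T^{-c}|x_Y|$. By Lemma \ref{lem:bound}, the terms on the left with $Y\neq Y_0$ contribute $O(T^{-A+c}\|e\|^c)$.

On the right, since $S_1\neq\emptyset$, only the frames $x_b=\left(\begin{smallmatrix}b\\1\end{smallmatrix}\right)$ occur, with $b$ rational and skew-Hermitian. The term at $b$ is $O(T^{cA}|x_b|^{-A+c}\|e\|^c)$. For a suitable $c_2$, those with $b$ outside $\cB=\{b:\|b\|\leq T^{c_2}\}$ therefore also contribute $O(T^{-A+c}\|e\|^c)$.

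\smallskip\noindent\emph{Step 2: averaging over $y$.}
Let $\Lambda=\cO_{E,S}^N$, and normalize the measure on $E_S^N$ so that $\Lambda$ has covolume $1$. Fix $\varphi\in C_c^\infty(E_S^N)$, supported near $\eps$, with integral $1$. For $\mu\in F_S^\times$, let $\mu x$ denote $x$ scaled by $\mu$ at the places of $S$ only. Put $\chi_s(\mu)=\omega_{\sigma^*}(\mu)|\mu|^{N(1-s)'}$. If $\mu$ is rational, then $\theta(x,\cM f_s)=\chi_s(\mu)\theta(\mu x,\cM f_s)$.

Now let $b\in\cB$, $z\in E^N$, $\mu\in F_S^\times$, and let $a\in M(\A)$ be \emph{arbitrary}. Define $y$ by
\[ v(a)b+ya_S^*=\mu^{-1}z, \]
and let $g=g(a,y)$. Then $e_0\mu g_S^{-1}x_b=z$, so that we may put
\[ \Psi_{b,z}(a,\mu)=\frac{\varphi(y)}{|\mu|^N|\det a_S|}\int_{\Re s=1-A}\kappa(s)\gamma_S(s)\eta_s(\nu(g_S))\chi_s(\mu)\,\theta(\mu g^{-1}x_b,\cM f_s)\,ds. \]

Suppose that $a\in\mathcal D$, and that $Dv(a)\in\Lambda$ for a positive integer $D\leq T^{c_4}$. Put $Q=T^{c_5}$ and $R=Q^3$, where $c_4$ will be chosen later and $c_5$ is large in terms of it. Let $\mu\in[R,2R]$ be an integer prime to $S_0$. Sum the result of Step 1 over $ya_S^*\in\mu^{-1}\Lambda$, with weights $\varphi(y)|\mu|^{-N}|\det a_S|^{-1}$. By Poisson summation the weights add up to $1+O(T^{-j})$ for every $j$. Also $\phi(a)\ll R^c$ and $\|e\|\ll R^c$. Therefore
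\begin{equation}\label{eq:average}
\phi(a)=\sum_{b\in\cB}\ \sum_{z\in\Lambda+\mu v(a)b}\Psi_{b,z}(a,\mu)+O(T^{-A}R^c).
\end{equation}
There are $O(R^c)$ non-zero terms, and in each $\|z\|\ll R^c$.

\smallskip\noindent\emph{Step 3: smoothness.}
Write $\mu=(rR,\mu_0)$, with the same component $rR$ at all infinite places, $r\in[1,2]$, and $\mu_0$ a unit at $S_0$. We claim that there is a $c_3$, depending on $c_1,c_2$ but not on $c_4,c_5$, with the following two properties.
\begin{enumerate}
\item[(i)] The derivatives of order $j$ of $\Psi_{b,z}$ in $(a_\infty,r)$ are $O(T^{c_3(A+j)}R^c)$.
\item[(ii)] $\Psi_{b,z}$ is unchanged when $a_{S_0}$ and $\mu_0$ are multiplied on the right by elements congruent to $1$ modulo $D_0$, for some integer $D_0\leq T^{c_3}$ composed of primes below $S_0$.
\end{enumerate}

The point is that $z$ stays fixed, so the range of summation in $\theta$ does not change. Consider the frame $x=R^{-1}\mu g_S^{-1}x_b\in X(F_S)$, where $R$ acts only at infinity. Its norm is $O(T^c)$, its derivatives of order $j$ are $O(T^{cj})$, and $e_0x$ is constant. At a point where some term of $\theta$ is non-zero, write $x=kx_0\beta^{-1}$ with $k\in\mathcal C$ and $\|\beta\|\ll T^c$. At nearby points $k^{-1}x\beta$ lies in $X_{e_0}(F_S)$, close to $x_0$. A fixed analytic local section of $H\to X_{e_0}$ now writes $x=khx_0\beta^{-1}$, where $h\in H(F_S)$ has derivatives of order $j$ of size $O(T^{cj})$ and does not depend on $\delta$.

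So differentiating $\theta$ replaces $\Omega$ by its derivatives, at a cost of $T^c$ each time. At $S_0$, the element $h$ fixes $\Omega$ if the variation is at most $T^{-c}$. The other factors in $\Psi_{b,z}$ vary in the same way, up to powers of $s$ which $\kappa_0$ absorbs. Finally apply Lemma \ref{lem:bound}. The power of $|\mu|$ in $\chi_s(\mu)$ cancels the one coming from $|\mu g^{-1}x_b|$, so no power $R^{A}$ appears. This proves the claim.

\smallskip\noindent\emph{Step 4: averaging over $\mu$.}
The arithmetic of $v(a)$ enters \eqref{eq:average} only through the cosets $\Lambda+\mu v(a)b$. We remove it with signed weights. Let $\mu^0\in\widehat\Z$ be $1$ at the primes below $S_0$ and $0$ elsewhere. Put
\[ w(\mu)=\sum_\alpha\exp(2\pi i\alpha(\mu-\mu^0)), \]
the sum being over $\alpha\in\Q/\Z$ of denominator at most $Q$. Let $d\leq Q$, and let $\Phi(\mu,r)$ be a smooth function on $\Z/d\times\mathbf R$ supported in $1\leq r\leq2$. Distinct fractions of denominator at most $Q$ differ by at least $Q^{-2}$. So Fourier expansion in $\mu$ and Poisson summation give, for $j\geq2$,
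\[ \frac1R\sum_{\mu\in\Z}w(\mu)\Phi(\mu,\mu/R)=\int\Phi(\mu^0,r)\,dr+O\big(Q^{3-j}\sup|\partial_r^j\Phi|\big). \]

Fix a smooth $\beta_0$ supported in $[1,2]$ with integral $1$. Apply this formula to $\beta_0(r)$ and, for each $b$, to
\[ \beta_0(r)\sum_{z\in\Lambda+\mu v(a)b}\Psi_{b,z}(a,(rR,\mu)), \]
both extended by zero when $\mu$ is not prime to $S_0$. By (ii), they have period at most $Q$ in $\mu$ if $c_5$ is large. Since $w(\mu)\ll Q^2$, we get from \eqref{eq:average} and (i), with $j$ large, that $\phi(a)=\phi_T(a)+O(T^{-A}R^c)$, where
\[ \phi_T(a)=\sum_{b\in\cB}\sum_{z\in\Lambda}\int\beta_0(r)\Psi_{b,z}(a,(rR,1))\,dr. \]
The function $\phi_T$ is defined and continuous for all $a$ with $\|a\|\leq T$, and it inherits (i) and (ii). None of the constants $c,c_i$ depends on $A$. So once $c_4,c_5$ are fixed, we can fix $A$ so that
\begin{equation}\label{eq:approx}
\phi(a)=\phi_T(a)+O(T^{-1})\qquad\text{if }\|a\|\leq T,\ Dv(a)\in\Lambda,\ D\leq T^{c_4}.
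\end{equation}

\smallskip\noindent\emph{Step 5: interpolation.}
Put $u=\phi_{2T}-\phi_T$, and let $\|a\|\leq T/C$ for a large constant $C$. For $v\in E_S^N$ near $v(a)$, let $r(v)\in M(F_S)$ be the identity matrix with last row replaced by $va_S$. Then $v(a\,r(v)^{-1})=v$.

There are constants $c_6,c_7$, independent of $c_4$, with the following properties. By (ii), $u(a\,r(v)^{-1})$ does not depend on $v_{S_0}$ in a ball of radius $T^{-c_6}$ about $v(a)_{S_0}$. By (i), its derivatives of order $j$ in $v_\infty$ are $O(T^{c_6(A+j)}R^c)$. If $D\asymp T^{c_4}$ is prime to $S_0$, the points of $D^{-1}\Lambda$ in this ball contain a grid in $E_\infty^N$ of mesh $O(T^{c_7-c_4})$.

Fix $c_4>c_6+c_7+1$. By \eqref{eq:approx}, $u\ll T^{-1}$ at the grid points near $v(a)$. Lagrange interpolation of a large fixed order $j$ gives
\[ u(a)\ll T^{-1}+T^{c_6A-j}R^c\ll T^{-1}. \]
So the functions $\phi_{2^k}$ converge locally uniformly. The limit is continuous, and agrees with $\phi$ on $\mathcal D$ by \eqref{eq:approx}. Taking $T\asymp\|a\|$ and using (i), we see that it has moderate growth.
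\end{proof}

\subsection{Proof of Theorem \ref{thm:converse}}
The extension of $\phi$ is left invariant under $\GL_N(E)$, by density. It is non-zero, since its Whittaker coefficient at $1$ is $\xi(1)W_\sigma(1)$; this is computed on $P(\A)\subset\mathcal D$ as in \cite[\S6]{CPS}. Any linear relation among right translates of $W_\sigma$ holds for $\phi$ on $\mathcal D$, and hence everywhere. So the $M(\A^S)$-module generated by $\phi$ is a quotient of $\bigotimes_{v\notin S}\mathcal W(\sigma_v)$. After convolution at $S$, we may suppose that $\phi$ is smooth, $K$-finite and of uniform moderate growth.

By \cite[I.3.4]{MW}, some constant term of $\phi$ has a non-zero projection $\phi'$ to a cuspidal representation of $L(\A_E)^1$, where $L$ is the Levi subgroup concerned. Let $A_L$ be the connected real split centre of $L$. At a good place $w$, the spherical Hecke algebra of $L$ is integral over that of $\GL_N$, which acts on $\phi'$ by scalars. So the translates of $\phi'$ under the centre of $L(E_w)\times L(E_{w'})$ span a finite-dimensional space, for any two good places $w,w'$. Up to scalars, these translations are translations by a subgroup of $A_L$, and it is dense if $w,w'$ have different residue characteristics. Hence $\phi'$ is $A_L$-finite.

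A linear combination of left translations by $A_L$ therefore sends $\phi'$ to a non-zero eigenvector. This gives a non-zero equivariant map from $\bigotimes_{v\notin S}\mathcal W(\sigma_v)$ to a representation $\Sigma_1\times\dots\times\Sigma_r$ induced from cuspidal representations. Every non-zero quotient of $\mathcal W(\sigma_v)$ has $\sigma_v$ as a quotient, and the theorem follows. \qed

\section{Tensor products of tempered representations}\label{sec:tensor}

Let $F$ now be a totally real or CM field. Let $\cT$ be the set of unitary cuspidal representations of the groups $\GL_n(\A_F)$, $n\geq1$, which are tempered at every finite place. We prove the following theorem by applying Theorem \ref{thm:converse} twice.

\begin{theorem}\label{thm:tensor}
\begin{enumerate}
\item For $\tau,\tau'\in\cT$ there is a unitary isobaric representation $\tau\boxtimes\tau'$ with parameter $\rec(\tau_v)\otimes\rec(\tau'_v)$ at every finite place $v$, and at every infinite place if $\tau_\infty$ and $\tau'_\infty$ are tempered.
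\item Every unitary cuspidal representation of rank at most $4$ lies in $\cT$.
\end{enumerate}
\end{theorem}

We first work over a CM field $E$. We write $\tau\otimes\tau'$ for the admissible representation whose local parameters are the tensor products of those of $\tau$ and $\tau'$.

\begin{lemma}\label{lem:infinity}
Let $\Sigma$ be unitary isobaric. Let $\sigma$ be irreducible admissible, isomorphic to $\Sigma$ at all finite places, with archimedean exponents in $(-1/2,1/2)$. Suppose that, for some cuspidal $\Pi$ and all Hecke characters $\chi$, the function $L(s,\sigma\times\Pi\chi)$ satisfies the expected functional equation. Then $\sigma\cong\Sigma$.
\end{lemma}
\begin{proof}
The products of the archimedean gamma factors of $\sigma\times\Pi\chi$ and of $\Sigma\times\Pi\chi$ agree. The gamma factor of $z^a\bar z^b$ is a constant times $\Gamma_\C(1-s-b)/\Gamma_\C(s+a)$. Take $\chi_w=(z/\bar z)^{k_w}$, with the integers $k_w$ large and far apart. The zeros then determine the multiset of the $a$ at each place, and the poles determine that of the $b$. We may cancel $\Pi$, because the group ring of $\C$ is a domain.

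It remains to pair the $a$ with the $b$. A pair must satisfy $a-b\in\Z$ and $|\Re(a+b)|<1$. The bipartite graph defined by these conditions is a disjoint union of paths, so the pairing is unique.
\end{proof}

\begin{proposition}\label{prop:first}
Let $\Pi$ be of the first kind and let $\tau$ be unitary cuspidal. Then $\Pi\otimes\tau$ is a unitary isobaric automorphic representation.
\end{proposition}
\begin{proof}
Let $N$ be the rank of $\sigma=\Pi\otimes\tau$. Take $m'=2N-1$ in \S\ref{subsec:statement}, and choose $l_3,l_4$ prime to the conductor of $\tau$. For $\Pi'$ of the second kind, $L(s,\Pi'\times\sigma)=L(s,(\Pi\boxtimes\Pi')\times\tau)$. This is nice by Theorem \ref{thm:regular}, since the two cuspidal representations on the right have different ranks. Theorem \ref{thm:converse} gives cuspidal representations $\Sigma_i|\det|^{t_i}$, with $\Sigma_i$ unitary and $t_i$ real.

Since $\Pi$ is tempered, we have $|\tr\sigma_w^k|\leq m|\tr\tau_w^k|$ for the powers of the Satake parameters. So the logarithm of the partial $L$-function of $\sigma\times\overline\sigma$ converges for $\Re s>1$. This function has a pole at $1-2\min t_i$, so all $t_i\geq0$. As the central character is unitary, all $t_i=0$. Thus $\sigma$ agrees with $\boxplus_i\Sigma_i$ at the finite places not above $l_3l_4$. A second choice of $l_3,l_4$ deals with these places, and Lemma \ref{lem:infinity} deals with the infinite ones.
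\end{proof}

\begin{proposition}\label{prop:second}
Let $\tau,\tau'$ be unitary cuspidal, and suppose that the exponents of both tend to $0$ along some infinite set of places. Then the conclusion of Theorem \ref{thm:tensor}(1) holds for $\tau,\tau'$.
\end{proposition}
\begin{proof}
We may suppose that $\sigma=\tau\otimes\tau'$ has rank $N\geq2$. Take $m=2N-1$, and $l_1,l_2$ prime to the conductors. For $\Pi$ of the first kind, $L(s,\Pi\times\sigma)=L(s,(\Pi\otimes\tau)\times\tau')$. This is nice by Proposition \ref{prop:first}, since every cuspidal summand of $\Pi\otimes\tau$ is ramified above $l_1$ and $\tau'$ is not.

Theorem \ref{thm:converse} again gives representations $\Sigma_i|\det|^{t_i}$. At every unramified place, $t_i$ is an average of exponents of $\sigma$, so $t_i=0$. We conclude as before, using Lemma \ref{lem:infinity} with $\Pi$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
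Suppose first that $F$ is CM. Part (1) is contained in Proposition \ref{prop:second}. For (2) we use Langlands' tensor power argument. Let $\pi$ have rank at most $4$. Then $\wedge^2\pi$ is unitary isobaric, by \cite{Kim} in rank $4$. By Rankin--Selberg theory, $\tr\pi_v$ and $\tr\wedge^2\pi_v$ are bounded on some infinite set of places. As $\pi$ is unitary, this bounds the characteristic polynomials of the Satake parameters, so the exponents tend to $0$ along this set. By induction, Proposition \ref{prop:second} constructs every tensor power of $\pi$. So if $t$ is an exponent of $\pi$ at a finite place, then $k|t|<1/2$ for all $k$, and $t=0$.

Now let $F$ be totally real. Each finite place splits in infinitely many quadratic CM extensions $E/F$, so (2) follows by base change. The representations $\tau_E\boxtimes\tau'_E$ agree after base change to the composita of these fields. By Ramakrishnan's descent criterion \cite[Appendix 1]{Kim}, all but finitely many of them are base changes of one isobaric $\Sigma$. It has the right parameter at every finite place.

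Suppose that $\tau_\infty,\tau'_\infty$ are tempered. At a real place $v$ the two parameters then agree on $\C^\times$, so their difference has the form $\sum_tn_{v,t}|\cdot|^{it}(1-\mathrm{sgn})$. Comparing the functional equations of $L(s,\Sigma\chi)$ and $L(s,\tau\times\tau'\chi)$, for $\chi$ of finite order, gives $\sum_v\chi_v(-1)n_{v,t}=0$ for each $t$. The signs are arbitrary, so all $n_{v,t}$ vanish.
\end{proof}

\section{From virtual lifts to automorphic lifts}\label{sec:end}

In this section we prove Theorem \ref{thmA}. Let $\cK$ be the free abelian group on $\cT$, with the inner product for which $\cT$ is orthonormal. By Theorem \ref{thm:tensor} it is a commutative ring, and the rank defines a ring homomorphism $\deg:\cK\to\Z$. Write $\overline x$ for the dual of $x$, and $x(v)$ for the trace of its Satake parameter. Rankin--Selberg theory gives
\begin{equation}\label{eq:inner}
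\langle x,y\rangle=\lim_{s\to1^+}\Big(\log\frac1{s-1}\Big)^{-1}\sum_vx(v)\overline{y(v)}q_v^{-s}.
\end{equation}
In particular $\langle xy,z\rangle=\langle x,\overline yz\rangle$. Call $x$ \emph{effective} if its coefficients are non-negative.

Let $\pi$ be unitary cuspidal of rank $n\leq4$. Its exterior powers lie in $\cK$, using \cite{Kim,Hen} when $n=4$. So we have a ring homomorphism $R\mapsto R(\pi)$ from the representation ring of $\GL_n$ to $\cK$. It is compatible with local parameters at the places specified in Theorem \ref{thmA}. This proves the assertions in the introduction about differences of isobaric representations. What remains is to show that $R(\pi)$ is effective, or cuspidal.

We will use the following remark twice. If $\pi\overline\pi$ satisfies a non-zero polynomial equation in $\cK$, then $\pi$ is of finite type. Indeed, the trace of the adjoint representation then takes finitely many values on the projective image of each local parameter, so this image is finite. At an infinite place where $\pi_v$ is not known to be tempered, we argue with infinitesimal characters instead. These are multiplicative under $\boxtimes$, by the first paragraph of the proof of Lemma \ref{lem:infinity}. So the equation forces the adjoint parameter to be trivial on $\C^\times$.

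\subsection{The case $n=2$}
We use the McKay graph of $\pi$. Its vertex set is $\cT\times\{0,1\}$, with $\langle\pi\Sigma,\Sigma'\rangle$ edges between $(\Sigma,0)$ and $(\Sigma',1)$. It is locally finite and has no loops, so it defines a Kac--Moody root system in $\cK\oplus\cK$. The products of the simple reflections in the two classes of vertices are
\[ (x,y)\mapsto(x,\pi x-y),\qquad(x,y)\mapsto(\overline\pi y-x,y). \]
Apply these alternately to the simple root $(1,0)$. By the Clebsch--Gordan rule, the coordinates obtained are character twists of the successive $\Sym^k(\pi)$. Every real root is positive or negative \cite{Kac}, and the degrees are positive. So each $\Sym^k(\pi)$ is effective.

If $\pi$ is not of finite type, the component of $(1,0)$ is infinite. It carries the positive eigenfunction $\deg$ of eigenvalue $2$, so it is $A_\infty$, $A^\infty_\infty$ or $D_\infty$ \cite{HPR}. If $\pi$ is not dihedral, it has vertices of degrees $1$, $2$ and $3$ \cite{GJ}. It is then $A_\infty$, and all $\Sym^k(\pi)$ are cuspidal.

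\subsection{The case $n=3$: reductions}
From now on $\pi$ has rank $3$ and is not of finite type. If $\pi$ is essentially self-dual, it is a twist of an adjoint lift from $\GL_2$ \cite{Ram}, and we are done.

Suppose that $\pi_L$ is not cuspidal for some soluble Galois extension $L/F$. Then it is a sum of three characters, which are not all equal because $\pi$ is not of finite type. Let $L_0$ be the fixed field of the subgroup of $\operatorname{Gal}(L/F)$ fixing each of them. If $\pi_{L_0}$ were cuspidal, they would be conjugate under this subgroup, hence equal. So $\pi_{L_0}$ is already a sum of three distinct conjugate characters, and $\operatorname{Gal}(L_0/F)$ is $A_3$ or $S_3$.

One of the characters descends to a cubic extension of $F$. Its induction, which is automorphic \cite{JPSS}, has the same base change to $L_0$ as $\pi$, and so differs from $\pi$ by a twist. Thus $\pi$ is induced from a character, and comes from a representation of the relative Weil group $W_{L_0/F}$. Every irreducible representation of this group is induced from a character of an intermediate field, and is automorphic. So every $R(\pi)$ is effective.

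We may now suppose that $\pi_L$ is cuspidal for every soluble $L/F$, so that it has no self-twists. Then $\pi_L$ is never essentially self-dual. Indeed, a character with $\pi_L^\vee\cong\pi_L\chi$ would be unique, hence Galois invariant, and the self-duality would descend through each cyclic step. By \cite[Theorem A]{RW}, it follows that
\begin{equation}\label{eq:RW}
\pi_L\boxtimes\tau\text{ is cuspidal for every soluble $L/F$ and cuspidal $\tau$ on }\GL_2(\A_L).
\end{equation}
Here the product is that of \cite{KS}.

Let $T$ be the maximal torus of $\mathrm{PU}(3)$, with simple roots $\alpha,\beta$ and Weyl group $W$. For a character $\lambda$ of $T$ put $o_\lambda=\sum_{w\in W}t^{w\lambda}$. Write $\Ad$ for the character of the $8$-dimensional adjoint representation, and $S_2$ for that of $\Sym^2$.

\begin{lemma}\label{lem:adjoint}
$\Ad(\pi)$ and $S_2(\pi)$ are cuspidal. The numbers $p(\lambda)=\langle o_\lambda(\pi),1\rangle$ satisfy
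\[ p(0)=6,\qquad p(\alpha)=-2,\qquad p(\alpha-\beta)=2,\qquad p(2\alpha)=-1. \]
\end{lemma}
\begin{proof}
The element $\Ad(\pi)=\pi\overline\pi-1$ is effective and self-dual. It contains no character, even after soluble base change.

For $\Sigma\in\cT$, let $\nu(\Sigma)$ be the order of the pole of $L(s,\Sigma,\Sym^2)/L(s,\Sigma,\wedge^2)$ at $s=1$. Neither function vanishes there \cite{Sha}, so $\nu(\Sigma)$ is $1$, $-1$ or $0$ according as $\Sigma$ is orthogonal, symplectic or not self-dual. Extend $\nu$ additively. Let $a$ and $b$ be the multiplicities of $1$ in the images of the irreducible representations $\mathbf{10}$ and $\mathbf{27}$ of $\PGL_3$. We have
\[ \Sym^2\Ad=1+\Ad+\mathbf{27}=S_2\overline{S_2},\qquad\wedge^2\Ad=\Ad+\mathbf{10}+\overline{\mathbf{10}}. \]
Therefore
\begin{equation}\label{eq:ab}
\|\Ad(\pi)\|^2=1+b+2a,\qquad\nu(\Ad(\pi))=1+b-2a,\qquad\|S_2(\pi)\|^2=1+b>0.
\end{equation}

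Suppose that $\Ad(\pi)$ is not cuspidal, and let $\Sigma$ be a summand of least rank. If the rank is $2$, then $\pi\Sigma$ contains $\pi$, contrary to \eqref{eq:RW}. If it is $3$, then $\Sigma$ is self-dual, so $1\boxplus\Sigma_L=\tau\boxtimes\overline\tau$ for some $L/F$ of degree at most $2$ and some cuspidal $\tau$ \cite{Ram}. Then the Rankin--Selberg square of $\pi_L\boxtimes\tau$ has a multiple pole, again contrary to \eqref{eq:RW}.

So there are two summands of rank $4$. By \eqref{eq:ab}, $\nu(\Ad(\pi))$ is congruent to $\|\Ad(\pi)\|^2$ modulo $4$ and exceeds its negative. This forces both summands to be orthogonal. By descent to $\mathrm{SO}_4$ \cite{GRS}, we have $\Sigma_L=\tau\boxtimes\overline{\tau'}$ for some $L/F$ of degree at most $2$ and cuspidal $\tau,\tau'$ with the same central character $\omega$. By \eqref{eq:RW}, $\pi_L\boxtimes\tau\cong\pi_L\boxtimes\tau'$.

Compare Satake parameters. Where $\tr\pi_w\neq0$ we get $\tau_w=\tau'_w$. Where $\tr\pi_w=0$, the cube of $\pi_w$ is scalar, and $\tau_w,\tau'_w$ have the same cube. Hence
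\[ \Sym^3\tau\boxplus\omega\tau'\cong\Sym^3\tau'\boxplus\omega\tau. \]
So either $\tau\cong\tau'$, or both symmetric cubes are non-cuspidal and $\tau,\tau'$ are dihedral or tetrahedral \cite{KS}. In each case $\Sigma$ contains a character after a soluble base change, which is a contradiction.

Thus $\Ad(\pi)$ is cuspidal, and \eqref{eq:ab} gives $a=b=0$. The values of $p$ follow from $o_\alpha=\Ad-2$, from $o_{2\alpha}=\Sym^2\Ad-\wedge^2\Ad-2$, and from $o_{\pm(\alpha-\beta)}=2(\mathbf{10}-\Ad+1)$ or its conjugate.
\end{proof}

\subsection{The Sato--Tate measure}
By \eqref{eq:inner}, there is a $W$-invariant probability measure $\mu$ on $T$ such that $\int f\,d\mu=\langle f(\pi),1\rangle$ for every $W$-invariant Laurent polynomial $f$. Let $dt$ be the Haar probability measure on $T$, and let $\Delta$ be the Weyl denominator.

\begin{proposition}\label{prop:haar}
We have $6\mu=|\Delta|^2dt$.
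\end{proposition}

This completes the proof of Theorem \ref{thmA}. Indeed, for $R$ irreducible it gives $\|R(\pi)\|^2=\int|\tr R|^2d\mu=1$. So $\pm R(\pi)$ is cuspidal, and the sign is positive because the degree is. Corollary \ref{corB} follows, since the $L$-function of a cuspidal representation of rank greater than $1$ is entire and does not vanish on $\Re s=1$.

For a Laurent polynomial $Q$ on $T$, write $[Q]_\lambda$ for its coefficients and $\|Q\|^2$ for the sum of their squares. We need an elementary lemma.

\begin{lemma}\label{lem:hexagon}
Let $Q\neq0$ have integer coefficients. Then $\|\Ad\cdot Q\|^2\geq6$. If equality holds then $\|Q\|^2\geq6$, and if equality holds again then $Q=\pm t^\lambda\Delta$ for some $\lambda$.
\end{lemma}
\begin{proof}
Up to a monomial, $\Ad=(1+t^\alpha)(1+t^\beta)(1+t^{\alpha+\beta})$. So the Newton polygon of $H=\Ad\cdot Q$ has edges in all six root directions, and has at least six vertices.

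Suppose that $\|H\|^2=6$. Then $H$ consists of six terms $\pm1$ at the vertices of an equiangular hexagon. For each root $\gamma$, $H$ is divisible by $1+t^\gamma$. So the vertices lie in pairs on lines parallel to $\gamma$, and two vertices differing by $k\gamma$ have coefficients in the ratio $(-1)^{k+1}$. In particular the long diagonals are parallel to roots. Hence the side lengths alternate, say $k,l,k,l,k,l$, and the diagonals have length $k+l$. Comparing a diagonal with the three sides that it cuts off gives $(-1)^{k+l+1}=(-1)^{l+1}=(-1)^{k+1}$. So $k$ and $l$ are even.

The edge polynomials of $Q$ are then, up to units, $(1-u^k)/(1+u)$ and $(1-u^l)/(1+u)$. So $Q$ has at least $3(k-1)+3(l-1)\geq6$ terms. Equality forces $k=l=2$. Then $H=\pm t^\lambda\Delta(t^2)$, and $Q=\pm t^\lambda\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:haar}]
The Fourier coefficients of $6\mu$ are the integers $p(\lambda)$. By the idempotent theorem \cite[Chapter 3]{Rud}, a measure on $T$ with integer Fourier coefficients is a finite integer combination of characters times Haar measures of closed subgroups. Group the terms according to the identity component $T_0$ of the subgroup. We get $6\mu=\sum_{T_0}\nu_{T_0}$, where each $\nu_{T_0}$ has integer Fourier coefficients and has polynomial densities on finitely many cosets of $T_0$. These measures are mutually singular, hence positive. Write $\nu_T=P\,dt$.

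\smallskip\noindent\emph{Step 1: $P\neq0$.}
The support of $\mu$ is a finite union of cosets of subtori, so it is defined by polynomial equations. If an invariant $f$ vanishes on it, then $f(\pi)=0$, and so $f(1)=\deg f(\pi)=0$. Thus $1$ lies in the support. The support is infinite, since $\pi$ is not of finite type.

Suppose that $P=0$. Then $\nu_{T_0}\neq0$ for some circle $T_0$. For any real $W$-invariant measure $\nu$ with integer Fourier coefficients $\widehat\nu$, we have
\[ \int|S_2|^2d\nu=6\big(\widehat\nu(0)+3\widehat\nu(\alpha)+\widehat\nu(\alpha-\beta)+\widehat\nu(2\alpha)\big)\in6\Z. \]
For $\nu=6\mu$ the value is $6$. On $\SU(3)$ we have $S_2=\tr^2-\overline{\tr}$, so $|S_2|$ has only finitely many zeros on $T$. It follows that a single $W$-orbit of circles carries all of $|S_2|^2\mu$. In particular $1$ is not an atom of $\mu$, and so it lies in the support of $\nu=\nu_{T_0}$.

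Put $u=\widehat\nu$. Since $1$ is in the support, $u(\lambda)>-u(0)$ for all $\lambda$. The orbit of $T_0$ has $3$ or $6$ elements, so $u(0)\leq2$ and $\int|S_2|^2d\nu\leq2$. If $u(0)=1$, then $u\geq0$ everywhere and $\int|S_2|^2d\nu\geq6$. So $u(0)=2$, the orbit has $3$ elements, and $\mu$ has no atoms. We may suppose that $\nu$ is invariant under the reflection in $\alpha+\beta$. Lemma \ref{lem:adjoint} now reads
\begin{gather*}
u(\alpha+\beta)+2u(\alpha)=-2,\qquad u(\alpha-\beta)+2u(2\alpha+\beta)=2,\\
u(2\alpha+2\beta)+2u(2\alpha)=-1,
\end{gather*}
with all values in $\{-1,0,1,2\}$.

The first equation gives $u(\alpha+\beta)=0$ and $u(\alpha)=u(\beta)=-1$. Then
\[ 0<\int|(1+t^\alpha)(1+t^\beta)|^2d\nu=2u(\alpha-\beta). \]
The second equation shows that $u(\alpha-\beta)$ is even, so it equals $2$, and $t^\alpha=t^\beta$ on the support of $\nu$. The equations now give $u(k\alpha)=2,-1,0,0,-1$ for $k=0,\dots,4$. Hence $\int|1+t^\alpha+\dots+t^{4\alpha}|^2d\nu=10-8-2=0$. This is impossible, as $1$ is in the support.

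\smallskip\noindent\emph{Step 2: a Parseval identity.}
The map $f\mapsto f(\pi)$ extends to an isometry $L^2(\mu)^W\to\ell^2(\cT)$. For $\Sigma\in\cT$ we can therefore write $\langle f(\pi),\Sigma\rangle=\int fh_\Sigma\,d\mu$, with $h_\Sigma\in L^2(\mu)^W$ of norm at most $1$. The measure $6h_\Sigma\mu$ has the integer Fourier coefficients $\langle o_\lambda(\pi),\Sigma\rangle$. By the idempotent theorem, the density $P_\Sigma=h_\Sigma P$ of its absolutely continuous part is a Laurent polynomial with integer coefficients. Moreover $\|P_\Sigma\|^2\leq6\max P$, so the number of its terms is bounded independently of $\Sigma$.

Let $f$ be $1$ or $\Ad$. Apply the isometry to the functions $fo_{-\lambda}$, redefined to be $0$ on the null set which carries the singular part of $\mu$. We find
\begin{equation}\label{eq:parseval}
\sum_{\Sigma\in\cT}[fP_\Sigma]_\lambda[fP_\Sigma]_{\lambda'}=\sum_{w\in W}[f^2P]_{\lambda-w\lambda'}=[f^2P]_{\lambda-\lambda'},
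\end{equation}
the second equality holding when $\lambda,\lambda'$ are dominant and far from the walls. By Lemma \ref{lem:adjoint}, $[f^2P]_0\leq6\|f(\pi)\|^2=6$.

\smallskip\noindent\emph{Step 3: counting.}
Split each $P_\Sigma$ into \emph{clusters}, by joining two of its terms when their exponents differ by at most twice the length of a root, and taking connected components. The clusters have bounded diameter. Distinct clusters of one $P_\Sigma$ still have disjoint supports after multiplication by $\Ad$.

Let $\cB$ be a translate of $\{i\alpha+j\beta:0\leq i,j<L\}$, far inside the dominant chamber, and let $\mathcal Q$ be the family of all clusters meeting $\cB$. Since $P\geq0$ and $P\neq0$, the matrix $([P]_{\lambda-\lambda'})_{\lambda,\lambda'\in\cB}$ is positive definite. By \eqref{eq:parseval}, at least $L^2$ of the $P_\Sigma$ therefore meet $\cB$. By the same identity, each point near $\cB$ lies in at most six clusters, so only $O(L)$ clusters lie near the boundary of $\cB$. Summing \eqref{eq:parseval} over $\lambda=\lambda'\in\cB$ gives
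\[ \sum_{Q\in\mathcal Q}\|fQ\|^2\leq6L^2+O(L)\qquad(f=1,\Ad). \]

Take $f=\Ad$ and apply Lemma \ref{lem:hexagon}. We find that $\#\mathcal Q=L^2+O(L)$, and that $\|\Ad\cdot Q\|^2=6$ with $O(L)$ exceptions. Now take $f=1$. We find that $Q=\pm t^\lambda\Delta$ with $O(L)$ exceptions. So $L^2+O(L)$ of the $P_\Sigma$ restrict on $\cB$ to a single translate of $\pm\Delta$, and only $O(L)$ others meet $\cB$.

Finally, fix $\gamma$ and sum \eqref{eq:parseval}, with $f=1$, over the pairs $\lambda,\lambda'\in\cB$ with $\lambda-\lambda'=\gamma$. We get $L^2[P]_\gamma=L^2[|\Delta|^2]_\gamma+O(L)$. Letting $L\to\infty$ gives $P=|\Delta|^2$. This has total mass $6$, so $\mu$ has no singular part.
\end{proof}

\end{document}
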